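\documentclass[oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Hur}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Goerss--Hopkins towers and the lifting problem for Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an action of a finite group on the $K$-theory of a Kirchberg algebra need not come from an action on the algebra. If every action of a finite group lifts, then its Sylow $2$-subgroup is cyclic or dihedral. On the other hand, every action of the Klein four-group lifts in the stable case. The obstructions come from comparing a Goerss--Hopkins tower with the deformation theory of modular representations.
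\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be a Kirchberg algebra, that is, a separable, nuclear, simple and purely infinite $C^*$-algebra, and assume that it satisfies the universal coefficient theorem (UCT). By the Kirchberg--Phillips theorem, any automorphism of $K_*(A)$, fixing the class of the unit if there is one, is induced by an automorphism of $A$ \cite{Phi,Ror}. The \emph{lifting problem} asks whether an action of a finite group on $K_*(A)$ is always induced by an action on $A$.

The answer is yes for the group of order two by Benson, Kumjian and Phillips \cite{BKP}, for groups of prime order by Spielberg \cite{Spi}, and for groups with cyclic Sylow subgroups by Katsura \cite{Kat1}. To our knowledge, the problem has remained open for every other finite group.

In this paper we show that the answer is no in general. We do so by treating the question as a realization problem and studying its tower of potential stages, following the approach to Goerss--Hopkins theory of Pstr\k{a}gowski and VanKoughnett \cite{PV}.

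\subsection{Actions which do not lift}

The quaternion group $Q_8$ acts by left multiplication on the ring $\Hur\cong\Z^4$ of Hurwitz quaternions, which is generated by $i$, $j$ and $\frac12(1+i+j+k)$.

\begin{thm}[\ref{thm:quaternion}]\label{thm:introA}
There is no action of $Q_8$ on a $C^*$-algebra $A$ such that $K_1(A)=0$ and $K_0(A)\cong\Hur$ as $Q_8$-modules.
\end{thm}

In particular, if $A$ is the stable UCT Kirchberg algebra with $K_0(A)=\Z^4$ and $K_1(A)=0$, then the surjection $\Aut(A)\to\GL_4(\Z)$ does not split over a certain subgroup of order $8$. The same is true for the unital algebra with these $K$-groups and $[1]=0$. There is also a counterexample among simple unital AF algebras, see Corollary~\ref{cor:AF}.

We say that a countable group $G$ has the \emph{lifting property} if, for every stable UCT Kirchberg algebra $A$, every action of $G$ on $K_*(A)$ is induced by an action on $A$. This property fails for large classes of groups.

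\begin{thm}[\ref{thm:main}, \ref{cor:sylow}]\label{thm:introB}
Let $G$ be a countable group, and suppose that either
\begin{enumerate}
\item $G$ contains $Q_8$, $\Z/2\times\Z/4$ or $(\Z/2)^3$, or
\item $G$ has $\Z/p\times\Z/p^2$ or $(\Z/p)^3$ as a retract, for an odd prime $p$.
\end{enumerate}
Then $G$ does not have the lifting property. In particular, a finite group with the lifting property has cyclic or dihedral Sylow $2$-subgroups.
\end{thm}

Here we count the Klein four-group as dihedral. When $G$ is finite, the counterexamples have $K_0$ free of finite rank and $K_1=0$.

\subsection{Actions which do lift}

One might now expect Katsura's theorem to be optimal. This is not the case.

\begin{thm}[\ref{thm:klein}]\label{thm:introC}
The group $\Z/2\times\Z/2$ has the lifting property.
\end{thm}

Together with \cite{Kat1}, these theorems show that the smallest order of a group without the lifting property is $8$. They also show that a finite abelian $2$-group has the property if and only if it is cyclic or the Klein four-group. We do not obtain a classification of all finite groups with the lifting property, see Remark~\ref{rem:open}.

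\subsection{Potential stages and the Tate construction}

Let us sketch the method. Write $\ku$ for connective complex $K$-theory, with $\pi_*\ku=\Z[u]$. Realizing a $\Z G$-module $M$ amounts to finding a $\ku$-module $X$ with $G$-action such that $X/u\simeq M$. As in \cite{PV}, we approximate $X$ by \emph{potential stages}, which are modules over the Postnikov truncations of $\ku$.

Suppose that $C\subseteq G$ is central of order $p$. The Tate construction $\ku^{tC}$ has $\pi_0=\Z_p[\zeta_p]$, and $u$ becomes the uniformizer $\zeta_p-1$ up to a unit. Thus, the Tate construction turns the formal parameter of the Goerss--Hopkins tower into an arithmetic one. If the Tate cohomology of $M$ over $C$ is concentrated in one parity, then a realization of $M$ lifts this mod $p$ representation of $G/C$ to $\Z_p[\zeta_p]$. When $p=2$, a potential $1$-stage lifts it to $\Z/4$. Our counterexamples are modules for which such a lift either does not exist or is incompatible with the homotopy fixed point spectral sequence of $G/C$.

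\subsection{Related work}

The lifting problem is a $K$-theoretic analogue of Steenrod's problem on equivariant Moore spaces, whose obstruction theory goes back to Cooke \cite{Coo}. Carlsson found counterexamples to Steenrod's problem for the groups $(\Z/p)^2$ \cite{Car}, and we borrow his idea of building modules as cones on cohomology classes. Theorem~\ref{thm:introC} shows that the two problems have different answers. Modules over $K$-theory with a finite group action, and their Tate constructions, were studied by Treumann \cite{Tre}.

Katsura's proof uses permutation presentations, which exist for all modules exactly when the Sylow subgroups are cyclic \cite{Kat2}. Lifting theorems for special modules or special algebras were proved by Izumi \cite{Izu} and by Barlak and Szab\'o \cite{BS}. The complementary uniqueness problem is reduced to equivariant $KK$-theory by the theorem of Gabe and Szab\'o \cite{GS}. The algebraic step in our proof of Theorem~\ref{thm:introC} adapts the classical analysis of lattices over the Klein four-group, due to Nazarova and Butler \cite{Naz,But}.

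\subsection{Notation and conventions}

For an $\mathbf{E}_\infty$-ring $R$, an \emph{$R$-module with $G$-action} is a functor from $BG$ to the $\infty$-category of $R$-modules. For $R=\Z$, these form the derived $\infty$-category $D(\Z G)$. If $G$ is finite, a \emph{lattice} is a $\Z G$-module which is free of finite rank over $\Z$. An object of $D(\Z G)$ is \emph{bounded} if its total homology is finitely generated.

\section{Potential stages for group actions}

In this section we translate the lifting problem into a question about $\ku$-modules, and we collect the obstruction theory that we need. Let $\ku_n=\tau_{\le 2n}\ku$, so that $\pi_*\ku_n=\Z[u]/u^{n+1}$, and let $\ku_\infty=\ku$.

\begin{defin}
Let $M$ be a $\Z G$-module and $0\le n\le\infty$. A \emph{potential $n$-stage} for $M$ is a connective $\ku_n$-module $X$ with $G$-action, together with an equivalence $\Z\otimes_{\ku_n}X\simeq M$. A potential $\infty$-stage is called a \emph{realization}.
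\end{defin}

Extension of scalars takes a realization to a potential $n$-stage for every $n$. A realization has $\pi_*X\cong M[u]$. A potential $1$-stage sits in a cofibre sequence
\begin{equation}\label{eq:onestage}
\Sigma^2M\to X\to M,
\end{equation}
and multiplication by $u$ on $X$ is the composite $\Sigma^2X\to\Sigma^2M\to X$.

\begin{prop}\label{prop:translation}
\leavevmode
\begin{enumerate}
\item If $G$ acts on a $C^*$-algebra $A$ with $K_1(A)=0$, then $K_0(A)$ has a realization.
\item If $G$ is finite and every countable $\Z G$-module has a realization, then $G$ has the lifting property.
\end{enumerate}
\end{prop}

\begin{proof}
Topological $K$-theory refines to a functor from $C^*$-algebras to $\KU$-modules \cite{BEL}. In the situation of (1), the connective cover of the $K$-theory spectrum of $A$ is thus a $\ku$-module with $G$-action. Its homotopy is $K_0(A)[u]$, so it is a realization.

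For (2), let $M_0,M_1$ be countable $\Z G$-modules with realizations $X_0,X_1$. Then $X=X_0[u^{-1}]\oplus\Sigma X_1[u^{-1}]$ is a $\KU[G]$-module with $\pi_iX=M_i$ for $i=0,1$.

By \cite{BEL}, the Kasparov category of separable $G$-$C^*$-algebras is the homotopy category of a $\KU$-linear stable $\infty$-category with countable coproducts. Since $KK^G_*(C(G),B)\cong K_*(B)$, the object $C(G)$ has endomorphism ring $\KU[G]$, and the exact functor it corepresents preserves countable coproducts. This functor is therefore fully faithful on the smallest stable subcategory $\mathcal{B}$ which contains $C(G)$ and is closed under countable coproducts. The image of $\mathcal{B}$ contains every $\KU[G]$-module built from countably many cells, and hence every module with countable homotopy groups. In particular, there is a $B\in\mathcal{B}$ with $K_i(B)\cong M_i$ as $\Z G$-modules.

The underlying algebra of $B$ is in the bootstrap class. We can also take $B$ to be nuclear. Indeed, cones of equivariant Kasparov classes are represented by semisplit extensions \cite{Tho}, and nuclearity is preserved by extensions and countable sums. By a theorem of Meyer \cite[\S2]{Mey}, any action on a separable nuclear $C^*$-algebra is $KK^G$-equivalent to an action on a stable Kirchberg algebra. Finally, if $A$ is a stable UCT Kirchberg algebra, then any isomorphism of abelian groups $K_*(A)\cong M_*$ is induced by an isomorphism from $A$ to this algebra, by the Kirchberg--Phillips theorem. We transport the action along it.
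\end{proof}

The next lemma will allow us to pass from a group to a larger one.

\begin{lemma}\label{lem:summand}
If $M\oplus M'$ has a potential $1$-stage, then so does $M$.
\end{lemma}

\begin{proof}
We apply \cite[Theorem 3.8]{PV} to the algebra $\ku$ in connective spectra with $G$-action and to its Postnikov section $\ku_1\to\Z$. The theorem provides an additive endofunctor $\Theta$ of $D(\Z G)_{\ge0}$ and a natural map $\Theta M\to M$, such that $M$ is extended from a connective $\ku_1$-module if and only if this map has a section. If $s$ is a section for $M\oplus M'$, then the component $M\to\Theta M$ of $s$ is a section for $M$.
\end{proof}

\begin{lemma}\label{lem:maps}
Let $X,X'$ be realizations of $M,M'$, and let $s\ge0$. If
\[
\Ext^{s+2j+1}_{\Z G}(M,M')=0\quad\text{for all }j\ge1,
\]
then every class in $\Ext^s_{\Z G}(M,M')$ is the reduction mod $u$ of a map $X\to\Sigma^sX'$.
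\end{lemma}

\begin{proof}
By adjunction, homotopy classes of equivariant $\ku$-linear maps $X\to\Sigma^nM'$ form the group $\Ext^n_{\Z G}(M,M')$. We have $X'\simeq\varprojlim X'/u^j$, and there are fibre sequences
\[
X'/u^{j+1}\to X'/u^j\to\Sigma^{2j+1}M'.
\]
Thus, the obstructions to lifting $X\to\Sigma^sM'$ up this tower lie in the given groups.
\end{proof}

\begin{lemma}\label{lem:twoofthree}
Let $G$ be finite, and consider a short exact sequence of $\Z G$-modules in which one term is cohomologically trivial. If one of the other two terms has a realization, then both do.
\end{lemma}

\begin{proof}
A cohomologically trivial module $R$ has projective and injective dimension at most one \cite[Chapter IX]{Ser}. In particular, it is the cokernel of an injection of free modules. Free modules are realized by sums of copies of $\ku[G]$, so Lemma~\ref{lem:maps} shows that $R$ has a realization.

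Let $M$ be the other term which is known to have a realization. Up to a shift, the remaining term is the cofibre of a class in $\Ext^s(R,M)$ or $\Ext^s(M,R)$, with $s\in\{0,1\}$. This class lifts by Lemma~\ref{lem:maps}, and the same shift of the cofibre of a lift is the required realization. It is connective because it is bounded below and its reduction mod $u$ is discrete.
\end{proof}

\section{The Tate construction of a potential stage}

In this section we show that potential stages give rise to lifts of modular representations. Throughout, $G$ is a finite group, $C\subseteq G$ is a central subgroup of prime order $p$, and $Q=G/C$.

If $X$ is a spectrum with $G$-action, then $X^{tC}$ is a spectrum with $Q$-action. Fix a faithful character $\lambda$ of $C$, and let $y\in\ku^2(BC)$ be its Euler class, so that $\lambda=1+uy$. The ring $\ku^*(BC)$ is the quotient of $\ku^*[[y]]$ by $((1+uy)^p-1)/u$, and $\ku^{tC}$ is obtained from $\ku^{hC}$ by inverting $y$. It follows that
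\[
\pi_*\ku^{tC}\cong\OO[y^{\pm1}],\qquad \OO=\Z_p[\zeta],\qquad \varpi:=\zeta-1=uy,
\]
where $\zeta$ is a primitive $p$-th root of unity. Reducing mod $u$ gives $\pi_*\Z^{tC}\cong\F_p[y^{\pm1}]$. As $C$ is central, $Q$ acts trivially on both rings.

\begin{defin}
An object $M\in D(\Z G)$ is \emph{even} if $\pi_*M^{tC}=\widehat H^{-*}(C;M)$ vanishes in odd degrees. In this case, we write $N(M)$ for the $\F_pQ$-module $\pi_0M^{tC}$.
\end{defin}

Our examples are most easily constructed as complexes, from which we extract modules as follows.

\begin{defin}
A \emph{lattice model} of a bounded object $M\in D(\Z G)$ is a lattice $S$ together with a map $M\to\Sigma^mS$, for some $m$, whose fibre is a perfect complex.
\end{defin}

Lattice models exist: one can take the $m$-th syzygy in a resolution of $M$ by finitely generated free modules, for $m$ large. The Tate construction vanishes on perfect complexes, so $M^{tC}\simeq(\Sigma^mS)^{tC}$ as $\Z^{tC}$-modules with $Q$-action.

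\begin{prop}\label{prop:tate}
Let $M$ be bounded and even, with lattice model $M\to\Sigma^mS$, and let $N=N(M)$. Given a potential stage $X$ for $S$, put $Y=(\Sigma^mX)^{tC}$ and $L=\pi_0Y$.
\begin{enumerate}
\item If $X$ is a realization, then $\pi_*Y$ is concentrated in even degrees, $L$ is a finite free $\OO$-module with a linear $Q$-action, and $Y\to Y/u\simeq M^{tC}$ induces an isomorphism $L/\varpi L\cong N$.
\item If $p=2$ and $X$ is a potential $1$-stage, then $\pi_*Y$ is concentrated in even degrees, and $L$ is a free $\Z/4$-module. The cofibre sequence
\[
\Sigma^2M^{tC}\to Y\to M^{tC}
\]
induces $0\to 2L\to L\to L/2L\to0$ on $\pi_0$. In particular, $L/2L\cong N$ as $Q$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), each $(\Sigma^mX/u^j)^{tC}$ is a finite extension of even suspensions of $M^{tC}$. Hence its homotopy groups are finite and concentrated in even degrees. The Tate construction commutes with limits of Postnikov towers \cite[Lemma I.2.6]{NS}, so $Y$ has even homotopy and $L$ is $\varpi$-adically complete. Since both $Y$ and $Y/u$ have even homotopy, $\varpi=uy$ acts injectively on $L$ with cokernel $N$. As $N$ is finite, $L$ is finite free.

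For (2), the cofibre sequence comes from \eqref{eq:onestage}. By evenness, it induces a short exact sequence
\[
0\to\pi_{-2}M^{tC}\to L\to\pi_0M^{tC}\to0.
\]
When $p=2$ we have $uy=-2$. By the description of $u$ following \eqref{eq:onestage}, multiplication by $-2$ on $L$ is the composite of the surjection $L\to\pi_0M^{tC}$, the isomorphism $y\colon\pi_0M^{tC}\to\pi_{-2}M^{tC}$, and the injection $\pi_{-2}M^{tC}\to L$. So its kernel and its image both equal the kernel of $L\to N$, and the claim follows.
\end{proof}

The lattice $L$ is very constrained when $N$ is a trivial representation.

\begin{lemma}\label{lem:diagonal}
Let $Q$ be an abelian $p$-group acting linearly on a finite free $\OO$-module $L$, and suppose that it acts trivially on $L/\varpi L$. Then $L$ is a direct sum of rank one modules $\OO_\chi$, where $\chi\colon Q\to\langle\zeta\rangle$ are characters.
\end{lemma}

\begin{proof}
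Write $g\in Q$ as $1+\varpi T$. An eigenvalue $\eta$ of $g$ is a $p$-power root of unity for which $(\eta-1)/\varpi$ is integral, so $\eta^p=1$. As $g$ has finite order, it follows that $g^p=1$. Hence $T$ is annihilated by the polynomial with roots $(\zeta^j-1)/\varpi$, for $0\le j<p$. These roots are distinct mod $\varpi$, so $L$ is the direct sum of the eigenspaces of $T$. The operators for different $g$ commute, so they can be diagonalized simultaneously.
\end{proof}

For the rest of the section, assume that $G=C\times Q$. An element $g\in Q$ determines a homomorphism $C\times\Z\to G$. An object of $D(\Z[C\times\Z])$ is an object of $D(\Z C)$ with an automorphism, and the action of $g$ on $N(M)$ depends only on the pullback of $M$ to $C\times\Z$.

Choose $x\in H^1(C;\Z/p)$ with integral Bockstein $\beta x=y$. For a homomorphism $\chi\colon Q\to\Z/p$, we put
\[
z_\chi=\beta(x\chi)\in H^3(G;\Z).
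\]

\begin{lemma}\label{lem:zclasses}
Let $M$ be the fibre of the map $\Sigma^{-2}\Z^r\to\Sigma\Z^s$ given by a matrix $(z_{\chi_{ab}})$. Then $M$ is even, and $N(M)\cong\F_p^s\oplus\F_p^r$ with $g\in Q$ acting by
\[
\begin{pmatrix}1&\pm(\chi_{ab}(g))\\0&1\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
The long exact sequence shows that $M$ is even and that $N(M)$ is an extension of trivial modules. So we only need the map $\F_p^r\to\F_p^s$ induced by $g-1$. The pullback of $z_\chi$ to $C\times\Z$ is $\chi(g)y\sigma$, where $\sigma\in H^1(\Z;\Z)$ is the generator. Therefore, $M$ pulls back to $\Z^s\oplus\Sigma^{-2}\Z^r$ with the unipotent automorphism whose off-diagonal block is $\pm(\chi_{ab}(g))y$. It remains to recall that $y$ acts invertibly on Tate cohomology.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $Y$ be a $\ku^{tC}$-module with $Q$-action, and let $\chi\colon Q\to\langle\zeta\rangle$ be a character. Then there is a $\ku^{tC}$-module $Y(\chi)$ with $Q$-action such that
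\[
\pi_*Y(\chi)\cong\pi_*Y\otimes_\OO\OO_\chi\qquad\text{and}\qquad Y(\chi)/u\simeq Y/u,
\]
compatibly with reduction mod $u$.
\end{lemma}

\begin{proof}
Tensoring with line bundles defines a map of $\mathbf{E}_\infty$-groups $BU(1)\to\GL_1(\ku)$, see \cite{ABG}. Its composite to the discrete group $\GL_1(\Z)$ is null. Taking maps out of $BC$, we obtain a map
\[
\mathrm{Hom}(C,U(1))\to\GL_1(\ku^{hC})\to\GL_1(\ku^{tC})
\]
which sends $\lambda$ to $\zeta$ and becomes null in $\GL_1(\Z^{tC})$. Thus, $\chi$ determines a $Q$-action on the free $\ku^{tC}$-module of rank one, with $\pi_0\cong\OO_\chi$, which is trivialized mod $u$. We let $Y(\chi)$ be the tensor product of $Y$ with this module.
\end{proof}

\section{Obstructions from modular representations}

In this section we give two counterexamples at the prime two. Both come from the following representation of the Klein four-group $V=\langle g_1,g_2\rangle$.

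\begin{lemma}\label{lem:nolift}
Let $J\in\GL_2(\F_2)$ have trace $1$. Let $N=\F_2^2\oplus\F_2^2$, with $g_i$ acting by $\left(\begin{smallmatrix}1&A_i\\0&1\end{smallmatrix}\right)$, where $A_1=1$ and $A_2=J$. Then $N$ is not the reduction of a free $\Z/4$-module with $V$-action.
\end{lemma}

\begin{proof}
Suppose that it is, and write the lifted matrices as
\[
g_i=\begin{pmatrix}1+2a_i&B_i\\2c_i&1+2d_i\end{pmatrix},\qquad B_i\equiv A_i\pmod 2.
\]
All equations below are over $\F_2$. The upper left block of the relation $g_i^2=1$ gives $A_ic_i=0$, so $c_i=0$. The upper right block gives $A_i+a_iA_i+A_id_i=0$, so that $a_i=1+A_id_iA_i^{-1}$.

The upper right block of the relation $g_1g_2=g_2g_1$ gives $a_1A_2+A_1d_2=a_2A_1+A_2d_1$. Substituting for the $a_i$, we obtain
\[
J+d_1J+d_2=1+Jd_2J^{-1}+Jd_1.
\]
Taking traces yields $\tr J=\tr 1=0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:quaternion}
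The $Q_8$-lattice $\Hur$ has no potential $1$-stage. In particular, it is not isomorphic to $K_0(A)$ for any $Q_8$-$C^*$-algebra $A$ with $K_1(A)=0$.
\end{thm}

\begin{proof}
Take $C=\{\pm1\}$, so that $Q=V$. The generator of $C$ acts on $\Hur$ by $-1$. Hence $\Sigma\Hur$ is even, with $N(\Sigma\Hur)\cong\Hur/2\Hur$, and $\Hur$ is a lattice model for it.

Let $\mathfrak p=(1+i)\Hur$ be the two-sided ideal above $2$. It has index $4$ and satisfies $\mathfrak p^2=2\Hur$. For each $g\in\{i,j,k\}$ we have $(g-1)\Hur=\mathfrak p$. Thus, $g-1$ annihilates $\mathfrak p/2\Hur$ and induces an isomorphism $\Hur/\mathfrak p\to\mathfrak p/2\Hur$.

It follows that in a suitable basis of $\Hur/2\Hur$, the elements $i$ and $j$ act by matrices $\left(\begin{smallmatrix}1&A_1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&A_2\\0&1\end{smallmatrix}\right)$, where $A_1$, $A_2$ and $A_1+A_2$ are all invertible. We can arrange that $A_1=1$. Then $A_2$ has no eigenvalue in $\F_2$, so its characteristic polynomial is $t^2+t+1$ and its trace is $1$. The first claim now follows from Proposition~\ref{prop:tate}(2) and Lemma~\ref{lem:nolift}, and the second from Proposition~\ref{prop:translation}(1).
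\end{proof}

\begin{cor}\label{cor:AF}
There is a simple unital AF algebra $A$ and an action of $Q_8$ on the ordered group $K_0(A)$, fixing $[1]$, which is not induced by an action on $A$.
\end{cor}

\begin{proof}
Order $\Hur\oplus\mathbb{Q}$ by declaring $(h,q)>0$ when $q>0$, and take $(0,1)$ as the order unit. This is a simple dimension group, so it is $K_0$ of a simple unital AF algebra \cite{EHS}. Let $Q_8$ act trivially on $\mathbb{Q}$. By Theorem~\ref{thm:quaternion} and Lemma~\ref{lem:summand}, the resulting module has no realization.
\end{proof}

\begin{rem}
Blackadar asked whether automorphisms of finite order of the $K$-theory of an AF algebra lift to automorphisms of the same order \cite[10.11.3]{Bla}. Corollary~\ref{cor:AF} disproves the extension of this statement to all finite groups. It says nothing about the original cyclic case.
\end{rem}

\begin{prop}\label{prop:rankthreetwo}
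There is a $(\Z/2)^3$-lattice which has no potential $1$-stage.
\end{prop}

\begin{proof}
Write $G=C\times V$, and let $\chi_1,\chi_2\colon V\to\Z/2$ be the basis dual to $g_1,g_2$. Let $M$ be the fibre of
\[
z_{\chi_1}\cdot1+z_{\chi_2}\cdot J\colon\Sigma^{-2}\Z^2\to\Sigma\Z^2.
\]
By Lemma~\ref{lem:zclasses}, $M$ is even and $N(M)$ is the module of Lemma~\ref{lem:nolift}. By Proposition~\ref{prop:tate}(2), no lattice model of $M$ has a potential $1$-stage.
\end{proof}

\section{Obstructions from differentials}

In this section we treat the remaining groups and prove Theorem~\ref{thm:introB}. Here $G=C\times Q$, and $N(M)$ will be a trivial representation, so that it certainly lifts. The obstruction is instead found in the homotopy fixed point spectral sequence
\begin{equation}\label{eq:hfpss}
E_2^{s,t}=H^s(Q';\pi_tM^{tC})\Longrightarrow\pi_{t-s}(M^{tC})^{hQ'}
\end{equation}
of a subgroup $Q'\subseteq Q$. If $M$ is bounded and even, then each $E_2^{s,t}$ is finite, so the spectral sequence converges strongly, and $d_r=0$ for even $r$.

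The spectral sequence \eqref{eq:hfpss} is a module over the one for $M=\Z$, whose $E_2$-term is $H^*(Q';\F_p)[y^{\pm1}]$. The latter degenerates, because $\Z^{tC}$ is a product of Eilenberg--MacLane spectra with trivial $Q$-action.

We begin with the case where $Q=\langle g\rangle$ is cyclic of order $p^2$. Let $Q'=\langle g^p\rangle$, and let $a\in H^2(Q;\Z)$ be a generator. It defines a natural transformation $a\colon\Sigma^{-2}M\to M$ on $D(\Z G)$, and we say that $M$ is \emph{$a$-nilpotent} if some power of this map is zero. The $a$-nilpotent objects are closed under extensions and include the cofibres of powers of $a$.

\begin{lemma}\label{lem:Mzero}
There is a bounded even object $M_0\in D(\Z G)$ such that
\begin{enumerate}
\item $M_0$ is an iterated extension of bounded even objects $T_1,\dots,T_{p+1}$ with $N(T_j)\cong\F_p$, and
\item $Q'$ acts non-trivially on $N(M_0)$.
\end{enumerate}
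\end{lemma}

\begin{proof}
Let $E=C\times Q'$, and choose an isomorphism $\chi\colon Q'\to\Z/p$. The class $z_\chi\in H^3(E;\Z)$ is adjoint to a map
\[
f\colon\Sigma^{-2}\Z[G/E]\to\Sigma\Z.
\]
Restricted to $E$, this is the row vector $(z_\chi,\dots,z_\chi)$ of length $p$. By Lemma~\ref{lem:zclasses}, the fibre of $f$ is even and $Q'$ acts non-trivially on $N(\fib f)$.

Let $E$ act on $\Z[\zeta]$ through the faithful character of $C$. The exact sequence $0\to\Z\to\Z[C]\to\Z[\zeta]\to0$ gives a map $\Z[\zeta]\to\Sigma\Z$ which becomes an equivalence after applying $(-)^{tC}$. Inducing to $G$, we obtain a map
\[
W:=\Ind_E^G\Z[\zeta]\to\Sigma\Z[G/E]
\]
with the same property. Let $M_0$ be the fibre of the composite
\[
\Sigma^{-3}W\to\Sigma^{-2}\Z[G/E]\xrightarrow{f}\Sigma\Z.
\]
Then $M_0^{tC}\simeq(\fib f)^{tC}$, which proves (2).

We have $W\cong\Z[\zeta][g]/\prod_j(g-\zeta^j)$, so $W$ has a filtration with $p$ quotients, each of which restricts to $\Z[\zeta]$ as a $C$-module. Their threefold desuspensions are even with $N\cong\F_p$. Together with $\Z$, these are the objects required in (1).
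\end{proof}

We now multiply the attaching maps of $M_0$ by powers of $a$. This makes the action on $N$ trivial without changing anything after inverting $a$.

\begin{lemma}\label{lem:rescale}
There is a bounded even object $M$ such that $N(M)$ is a trivial $Q$-module of dimension $p+1$, together with a map $M\to M_0$ whose cofibre is $a$-nilpotent.
\end{lemma}

\begin{proof}
Write the filtration of $M_0$ as a sequence of cofibre sequences
\[
M_0^{j-1}\to M_0^j\to T_j\to\Sigma M_0^{j-1},\qquad M_0^0=0.
\]
We construct maps $M^j\to M_0^j$ with $a$-nilpotent cofibre by induction, such that $M^j$ is even and $N(M^j)$ is trivial of dimension $j$. We start with $M^0=0$.

Suppose that $a^n$ vanishes on the cofibre of $M^{j-1}\to M_0^{j-1}$. By naturality of $a$, the composite
\[
\Sigma^{-2n}T_j\xrightarrow{a^n}T_j\to\Sigma M_0^{j-1}
\]
then lifts to a map $h\colon\Sigma^{-2n}T_j\to\Sigma M^{j-1}$. Let $M^j$ be the fibre of
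\[
h\circ a\colon\Sigma^{-2n-2}T_j\to\Sigma M^{j-1}.
\]
It is even, and there is an induced map $M^j\to M_0^j$. The cofibre of this map is an extension of the previous cofibre and the cofibre of $a^{n+1}$ on $T_j$, so it is $a$-nilpotent.

The class $a$ pulls back to zero along the homomorphism $C\times\Z\to G$ determined by $g$. Hence the pullback of $M^j$ splits as $M^{j-1}\oplus\Sigma^{-2n-2}T_j$. By induction, $g$ acts trivially on $N(M^j)$.
\end{proof}

\begin{prop}\label{prop:ranktwo}
Let $S$ be a lattice model of the object $M$ of Lemma~\ref{lem:rescale}. Then the $(\Z/p\times\Z/p^2)$-lattice $S$ has no realization. If $p=2$, it has no potential $1$-stage.
\end{prop}

\begin{proof}
We first show that the spectral sequence \eqref{eq:hfpss} for $M$ has a non-zero differential. The class $a$ restricts to a generator of $H^2(Q';\Z)$, so
\[
\Lambda:=\pi_0(\Z^{tC})^{hQ'}\cong\F_p[[\alpha]],\qquad\alpha=ay^{-1}.
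\]
For a bounded even object $P$, let $\rho(P)$ be the rank of $\pi_0(P^{tC})^{hQ'}$ over $\Lambda$. This module has a complete filtration whose associated graded $\bigoplus_sE_\infty^{2s,2s}$ is finitely generated over $\F_p[\alpha]$. Therefore, $\rho(P)=\dim E_\infty^{2s,2s}$ for large $s$.

Since $Q'$ acts non-trivially on the $(p+1)$-dimensional space $N(M_0)$, and its even cohomology is a quotient of the invariants, we have $\rho(M_0)\le p$. The map $M\to M_0$ has $a$-nilpotent cofibre, so $\rho(M)=\rho(M_0)\le p$. If the spectral sequence for $M$ degenerated, we would instead have $\rho(M)=p+1$.

Let $d_r$ be the first non-zero differential, so that $r$ is odd and $E_r=E_2$. Since $N=N(M)$ is trivial, the $E_2$-term is generated over $H^*(Q';\F_p)[y^{\pm1}]$ by $E_2^{0,0}=N$. Hence there is an $e\in N$ with $d_re\ne0$.

Suppose that $S$ has a realization, and let $Y$ and $L$ be as in Proposition~\ref{prop:tate}(1). By Lemma~\ref{lem:diagonal}, the subgroup $Q'$ of $p$-th powers acts trivially on $L$. As $L$ is torsion-free, $H^s(Q';L)=0$ for odd $s$. The spectral sequence for $Y^{hQ'}$ is then concentrated in even total degrees, so it degenerates. But $e$ is in the image of $H^0(Q';L)=L$, so $d_re=0$. This is a contradiction.

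Now suppose that $p=2$ and that $S$ has a potential $1$-stage, and let $Y$ and $L$ be as in Proposition~\ref{prop:tate}(2). The element $g$ acts on the $\Z/4$-module $L$ as $1+2T$ for some $T$, so $Q'=\langle g^2\rangle$ again acts trivially. The cofibre sequence $\Sigma^2M^{tC}\to Y\to M^{tC}$ is short exact on homotopy groups, so it induces a cofibre sequence of Whitehead towers. Its boundary map gives a map of spectral sequences $\partial$, which commutes with differentials up to sign.

On the $E_2$-term, $\partial$ is the connecting homomorphism of $0\to N\to L\to N\to0$, up to a power of $y$. Since $L$ is a free $\Z/4$-module with trivial action, this is $\mathrm{Sq}^1\otimes1$ on $H^*(Q';\F_2)\otimes N$. It is zero in degree $0$ and injective in odd degrees. We conclude that
\[
0=d_r\partial e=\partial d_re\neq0,
\]
which is again a contradiction.
\end{proof}

\begin{prop}\label{prop:rankthreeodd}
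If $p$ is odd, then there is a $(\Z/p)^3$-lattice which has no realization.
\end{prop}

\begin{proof}
Let $Q=Q'=(\Z/p)^2$. Write $H^*(Q;\F_p)=\Lambda(x_1,x_2)\otimes\F_p[a_1,a_2]$, where $a_i$ is the Bockstein of $x_i$, and put
\[
\xi=x_1a_2+x_2a_1\in H^3(Q;\F_p).
\]
We claim that $\xi$ is not in the image of $H^3(Q;\OO_\psi)\to H^3(Q;\F_p)$ for any character $\psi\colon Q\to\langle\zeta\rangle$.

If $\psi$ is trivial, the image is that of $H^3(Q;\Z_p)$, while the Bockstein of $\xi$ is $2a_1a_2\ne0$. If $\psi$ is non-trivial, regard it as a class $\psi_1x_1+\psi_2x_2\in H^1(Q;\F_p)$. Since $p\in\varpi^2\OO$, the module $\OO_\psi/\varpi^2$ is the self-extension of $\F_p$ with this class. So every element of the image is annihilated by $\psi$, whereas
\[
\psi\xi=x_1x_2(\psi_1a_1-\psi_2a_2)\ne0.
\]
This proves the claim.

A splitting of the $\Z$-module $\Z^{hC}$ into its homotopy groups gives a K\"unneth decomposition
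\[
H^5(G;\Z)\cong H^5(Q;\Z)\oplus H^3(Q;H^2(C;\Z))\oplus H^1(Q;H^4(C;\Z)).
\]
Let $\kappa$ be the class $\xi y$ in the middle summand, and let $M$ be the fibre of $\kappa\colon\Sigma^{-4}\Z\to\Sigma\Z$. Then $M$ is even. Since $\kappa$ pulls back to zero on $C\times\Z$ for every $g\in Q$, the module $N(M)$ is trivial. It has a basis $e_1,e_2$, where $e_1$ comes from $\Z$ and $e_2$ maps to the generator of $N(\Sigma^{-4}\Z)$. The attaching map $\kappa$ is detected by $\xi y$ in filtration three. Thus, in \eqref{eq:hfpss} we have
\[
d_3e_1=0\qquad\text{and}\qquad d_3e_2=\pm\xi e_1,
\]
where we suppress powers of $y$.

Suppose that a lattice model of $M$ has a realization, and let $Y$ and $L$ be as in Proposition~\ref{prop:tate}(1). By Lemma~\ref{lem:diagonal}, $L$ is the sum of two characters. A generator of one of them reduces to a vector $e\notin\F_pe_1$. Replacing $Y$ by a twist as in Lemma~\ref{lem:twist}, we may assume that this character is trivial. Then $e$ lifts to $H^0(Q;L)$, so $d_3e$ lifts to $H^3(Q;L)$.

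Now $d_3e$ is a non-zero multiple of $\xi e_1$. Projecting to a summand $\OO_\psi$ of $L$ in whose reduction $e_1$ has a non-zero component, we find that $\xi$ lifts to $H^3(Q;\OO_\psi)$. This contradicts the claim.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be a countable group satisfying condition \textup{(1)} or \textup{(2)} of Theorem~\ref{thm:introB}. Then there is a countable $\Z G$-module, free over $\Z$ and of finite rank if $G$ is finite, which is not isomorphic to $K_0(A)$ for any $G$-$C^*$-algebra $A$ with $K_1(A)=0$. In particular, $G$ does not have the lifting property.
\end{thm}

\begin{proof}
In case (1), let $P\subseteq G$ be one of the three listed subgroups. By Theorem~\ref{thm:quaternion} and Propositions~\ref{prop:rankthreetwo} and~\ref{prop:ranktwo}, there is a $P$-lattice $S$ with no potential $1$-stage. The restriction of $\Ind_P^GS$ to $P$ contains $S$ as a direct summand. By Lemma~\ref{lem:summand}, $\Ind_P^GS$ has no realization.

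In case (2), let $G\to P$ be the retraction, and let $S$ be the $P$-lattice of Proposition~\ref{prop:ranktwo} or~\ref{prop:rankthreeodd}. A realization of its inflation to $G$ would restrict to a realization of $S$, so none exists.

The first claim now follows from Proposition~\ref{prop:translation}(1). For the second, recall that every countable abelian group is $K_0$ of a stable UCT Kirchberg algebra with $K_1=0$ \cite{Ror}.
\end{proof}

\begin{cor}\label{cor:sylow}
If a finite group has the lifting property, then its Sylow $2$-subgroups are cyclic or dihedral.
\end{cor}

\begin{proof}
Let $P$ be a Sylow $2$-subgroup. By Theorem~\ref{thm:main}, it contains none of $Q_8$, $\Z/2\times\Z/4$ and $(\Z/2)^3$. If $P$ has at most one involution, then it is cyclic or generalized quaternion \cite[III.8.2]{Hup}, and hence cyclic.

Otherwise, a central involution and any other involution $t$ generate a four-group $V$. An element of $C_P(V)$ outside $V$ would generate, together with $V$, an abelian group containing one of the two excluded abelian groups. So $C_P(t)=C_P(V)=V$. It follows that $P=V$ or that $P$ has maximal class \cite[III.14.23]{Hup}. A $2$-group of maximal class is dihedral, semidihedral or generalized quaternion \cite[III.11.9]{Hup}, and the last two contain $Q_8$.
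\end{proof}

\section{The Klein four-group}

In this section we prove that every module over $G=\Z/2\times\Z/2$ has a realization. For a character $\chi\colon G\to\{\pm1\}$, write $\Z_\chi$ for the corresponding lattice of rank one. The key point is that the four surjections $\Z_\chi\to\F_2$ can be realized with a common target.

\begin{lemma}\label{lem:RP2}
There is a realization $K$ of the trivial module $\F_2$ with the following property. For each of the four characters $\chi$, there is a realization $X_\chi$ of $\Z_\chi$ and a map $X_\chi\to K$ whose reduction mod $u$ is the surjection $\Z_\chi\to\F_2$.
\end{lemma}

\begin{proof}
Identify $G$ with the group of diagonal matrices in $SO(3)$. Its characters on the coordinate axes are the three non-trivial characters $\chi_1,\chi_2,\chi_3$. For a $G$-space $B$, put
\[
\widetilde{\ku}[B]=\fib(\ku\otimes\Sigma^\infty_+B\to\ku).
\]
The reduced homology of $\mathbb{RP}^2$ is $\F_2$ in degree one, so $K=\Sigma^{-1}\widetilde{\ku}[\mathbb{RP}^2]$ is a realization of $\F_2$.

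Let $\ell_i\subseteq\mathbb{RP}^2$ be the projective line on which the $i$-th coordinate vanishes. It is a $G$-invariant circle which generates $H_1(\mathbb{RP}^2)$. The group acts on $H_1(\ell_i)$ by the product of the other two characters, which is $\chi_i$. Thus, we can take $X_{\chi_i}=\Sigma^{-1}\widetilde{\ku}[\ell_i]$.

For the trivial character, consider the complexification of the tautological line bundle on $\mathbb{RP}^2$. It is $G$-equivariant, so its Euler class is an equivariant map
\[
\ku\otimes\Sigma^\infty_+\mathbb{RP}^2\to\Sigma^2\ku,
\]
which restricts to a map $K\to\Sigma\ku$. Let $X_1$ be the fibre of the latter. Its reduction mod $u$ is an extension of $\F_2$ by the trivial module $\Z$. As an extension of abelian groups, it is classified by the first Chern class in $H^2(\mathbb{RP}^2;\Z)\cong\Ext^1_\Z(\F_2,\Z)$, which is non-zero. Hence the reduction is infinite cyclic, and $G$ acts trivially on it because it does so on the subgroup of index two. So $X_1\to K$ has the required property.
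\end{proof}

\begin{cor}\label{cor:kernels}
Let $P$ be a direct sum of modules of the form $\Z_\chi$, and let $W$ be an $\F_2$-vector space with trivial $G$-action. Then the kernel of any surjection $P\to W$ has a realization.
\end{cor}

\begin{proof}
After choosing a basis of $W$, the surjection is a column-finite matrix whose entries are either zero or the surjections $\Z_\chi\to\F_2$. By Lemma~\ref{lem:RP2}, it is the reduction of a map from a sum of modules $X_\chi$ to a sum of copies of $K$. The fibre of this map realizes the kernel.
\end{proof}

\begin{thm}\label{thm:klein}
Every module over $G=\Z/2\times\Z/2$ has a realization. In particular, $G$ has the lifting property.
\end{thm}

\begin{proof}
We reduce to Corollary~\ref{cor:kernels} by three applications of Lemma~\ref{lem:twoofthree}. Let $M$ be a $\Z G$-module. Replacing it by the kernel of a surjection from a free module, we may assume that $M$ is free over $\Z$.

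Let $\nu=\sum_{g\in G}g$. Choose elements $m_i\in M$ such that the classes $\nu m_i$ form a basis of $\nu(M/2)$, and let $F\to M$ be the resulting map from a free $\Z G$-module. The map $F/2\to M/2$ is injective on the socle $\nu(F/2)$, and hence injective. The kernel of $F\to M$ is therefore a $2$-divisible subgroup of a free abelian group, so it is zero. The quotient $M'=M/F$ has no $2$-torsion, and by construction $\nu M'\subseteq2M'$. It suffices to realize $M'$.

Regard $M'$ as a submodule of $M'[\frac12]$, and let $e_\chi=\frac14\sum_g\chi(g)g$. Since
\[
2e_\chi=\tfrac12\nu-\sum_{\chi(g)=-1}g,
\]
we have $2e_\chi M'\subseteq M'$. Put $\widetilde M=\bigoplus_\chi e_\chi M'$, which contains $M'$, and let $W=\widetilde M/M'$. Then $2W=0$. Moreover, $G$ acts trivially on $W$, because $g-1$ acts on $e_\chi M'$ by $0$ or $-2$.

Lifting a basis of $e_\chi M'/2$ for each $\chi$, we obtain a sum $P$ of modules $\Z_\chi$ and a map $P\to\widetilde M$ which is an isomorphism mod $2$. As $\widetilde M$ has no $2$-torsion, this map is injective and its cokernel $R$ is uniquely $2$-divisible. In particular, $R$ is cohomologically trivial.

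The composite $P\to W$ is surjective, so its kernel $P\cap M'$ has a realization by Corollary~\ref{cor:kernels}. The exact sequence
\[
0\to P\cap M'\to M'\to R\to0
\]
shows that $M'$ has one as well. The last statement follows from Proposition~\ref{prop:translation}(2).
\end{proof}

\begin{rem}\label{rem:open}
Among finite $2$-groups, our results leave undecided exactly the dihedral groups of order at least $8$. At odd primes we obtain less, since our obstructions lie beyond the first potential stage and Lemma~\ref{lem:summand} does not apply to them. In particular, we do not decide the case of $(\Z/p)^2$ for odd $p$. Finally, the counterexamples apply to all $C^*$-algebras with the given $K$-theory, but we have proved Theorem~\ref{thm:klein} only for stable Kirchberg algebras and not for unital ones.
\end{rem}

\end{document}
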